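\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Id}{Id}

\title{Standing waves of nonlinear Schr\"odinger equations\\ with an arbitrary bounded potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

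\begin{document}
\maketitle

\begin{abstract}
We determine all bounded $C^1$ potentials on $\Rn$, $n\geq2$, for which the subcritical focusing Schr\"odinger equation has a standing wave. If the potential increases along a one--parameter group of rigid motions, there is none, by a classical identity. We prove that in every other case there are standing waves of all large frequencies. The potential need not have a critical point, a symmetry or a limit at infinity.
\end{abstract}

\section{Why critical points?}

We look for nontrivial solutions of
\begin{equation}\tag{NLS}\label{NLS}
-\e^2\Delta u+(\lambda+V(x))u=|u|^{p-1}u,\qquad u\in H^1(\Rn),
\end{equation}
where $n\geq 2$, $\e>0$, $p>1$, and $p<\frac{n+2}{n-2}$ if $n\geq3$. A solution is the profile of a standing wave $e^{i\lambda t/\e}u(x)$, and we call $\lambda$ its frequency. Our only standing assumption is
\begin{description}
\item[$(V1)$] $V\in C^1(\Rn)\cap L^\infty(\Rn)$.
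\end{description}

The known existence results are of two kinds. Those of the first kind are local and concern small $\e$. Floer and Weinstein \cite{FW} attached a solution to a nondegenerate critical point of $V$. This was extended to topologically nontrivial critical points and to critical manifolds, see \cite{ABC,dPF,AMS,BT} and the thesis \cite{S}, which is our starting point. A positive solution with one peak can only concentrate at a critical point \cite{W}. Solutions concentrating on spheres or curves \cite{AMN,dPKW} require instead a stationary submanifold of a weighted volume.

The results of the second kind use the behaviour of $V$ at infinity: periodicity \cite{CZR}, a comparison with a problem at infinity \cite{L,R,BL}, or an asymptotic expansion \cite{dPWY,HLWW}.

There is also a classical obstruction. A \emph{Killing field} is a vector field $X(x)=Ax+b$ with $A$ skew--symmetric, and we write $XV=X\cdot\nabla V$. Solutions satisfy the momentum identity $\int u^2\,XV=0$. In particular none exists if $V$ increases in some direction, see \cite{CM}. Thus the following condition is necessary.
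\begin{description}
\item[$(V2)$] If $X$ is a Killing field and $XV\geq0$ on $\Rn$, then $XV\equiv0$.
\end{description}
It is much weaker than the hypotheses of the results above. {\sl Is there any other obstruction?} We prove that there is not.

\begin{theorem}\label{th:main}
Under $(V1)$ the following statements are equivalent.
\begin{description}
\item[(a)] \eqref{NLS} has a nontrivial solution for some $\e>0$ and some $\lambda\in\R$.
\item[(b)] There is $\lambda_0$ such that \eqref{NLS} has a nontrivial solution whenever $\e>0$ and $\lambda\geq\lambda_0(1+\e^2)$.
\item[(c)] $(V2)$ holds.
\end{description}
\end{theorem}

We can also prescribe where the solutions live. Put $\rho_u=u^2dx/\int u^2$. We call a compactly supported probability measure $\rho$ \emph{balanced} if $\int XV\,d\rho=0$ for every Killing field $X$. This means that the total force and the total torque exerted by $V$ on $\rho$ vanish.

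\begin{theorem}\label{th:meas}
Let $(V1)$--$(V2)$ hold. Then balanced measures exist. Given a balanced measure $\rho$, a number $\delta>0$ and an integer $m$, there is $\lambda_0$ such that for $\lambda\geq\lambda_0(1+\e^2)$ equation \eqref{NLS} has $m$ sign--changing solutions $u$, with different $L^2$ norms, satisfying
\[
\dist_1(\rho_u,\rho)<\delta .
\]
Conversely, if $\nabla V$ is bounded, every compactly supported $\dist_1$--limit of measures $\rho_u$ is balanced.
\end{theorem}

Here $\dist_1$ is the Kantorovich distance of order one. Let us point out three consequences, the first two of which are checked in the last section.
\begin{description}
\item[$(i)$] There are potentials \emph{without critical points} for which \eqref{NLS}, at a fixed frequency, is solvable for all $\e\in(0,1]$.
\item[$(ii)$] Every almost periodic $C^1$ potential has standing waves of all large frequencies. Such a potential may have no local minimum \cite{Sp}.
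\item[$(iii)$] A Dirac mass is balanced exactly when it sits at a critical point. Hence, under $(V2)$, every critical point carries solutions which concentrate there in measure as $\lambda\to\infty$, even if it is topologically trivial.
\end{description}

The proof starts from the perturbation method of Ambrosetti and Badiale \cite{AB}, \cite[Chapter 2]{S}. There one moves a single peak around, and the Melnikov function is $V$ itself. We move a whole rigid body made of peaks. If its mass distribution is $\rho$, the Melnikov function is $g\mapsto\int V(gx)\,d\rho(x)$ on the group of rigid motions. In Section \ref{sec:mel} we show that under $(V2)$ some $\rho$ gives this function a nondegenerate critical point. In Section \ref{sec:nets} we show that every $\rho$ is approximated by self--supporting frameworks of segments. In Sections \ref{sec:LS} and \ref{sec:fin} we replace the segments by chains of peaks and obtain exact solutions.

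Chains of peaks along a network in equilibrium were used for the autonomous equation by Musso, Pacard and Wei \cite{MPW} and by Ao, Musso, Pacard and Wei \cite{AMPW}, after an idea of Kapouleas \cite{K}. The nondegeneracy of some of those solutions is proved in \cite{AMW}. From these papers we borrow the use of equal signs for tension and of alternating signs for compression. Their networks are planar. Ours have to fill $\Rn$ and carry a prescribed mass, so we construct them from the beginning.

\medskip
\noindent{\bf Notation}
\begin{itemize}
\item $G$ is the group of orientation preserving isometries of $\Rn$ and $\fg$ is the space of Killing fields. For $Y\in\fg$, $e^Y\in G$ is the time--one map and $R_Y$ is its linear part.
\item $f(t)=|t|^{p-1}t$, $F(t)=|t|^{p+1}/(p+1)$ and $q=\min\{p,2\}$.
\item $c$ and $C$ are positive constants which may change from line to line. Thus $d^{C}$ is some fixed power of a large parameter $d$.
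\end{itemize}

\section{Preliminaries}

We first record the momentum identity in the form we need.

\begin{lemma}\label{lem:noether}
Let $u$ solve \eqref{NLS} and let $X\in\fg$. If $XV\geq0$, or if $u^2XV\in L^1$, then $\int u^2XV=0$.
\end{lemma}

\begin{proof}
Since $p$ is subcritical, $u\in H^2$. Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is a cut--off function equal to $1$ near the origin. Multiply the equation by $\chi_RXu$. Since $\dive X=0$ and $\nabla u\cdot\nabla(Xu)=\frac12X|\nabla u|^2$, we get
\[
\frac12\int\chi_Ru^2XV=\e^2\int(\nabla u\cdot\nabla\chi_R)Xu-\int\Big(\frac{\e^2}2|\nabla u|^2+\frac{\lambda+V}2u^2-F(u)\Big)X\chi_R .
\]
As $|X||\nabla\chi_R|\leq C$, the right--hand side tends to $0$ when $R\to\infty$.
\end{proof}

For $\lambda>0$ set $h=\e/\sqrt\lambda$ and $\mu=1/\lambda$. The function $\lambda^{1/(p-1)}u(\cdot/h)$ solves \eqref{NLS} if and only if
\begin{equation}\tag{$P$}\label{P}
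-\Delta u+u+\mu V(hx)u=f(u).
\end{equation}
In these variables $\rho_u$ will denote the image of $u^2dx/\int u^2$ under $x\mapsto hx$.

Let $U$ be the positive radial solution in $H^1$ of $-\Delta U+U=U^p$. We use two classical facts \cite{GNN,Kw,NT}. First, $U+|\nabla U|+|D^2U|\leq Ce^{-|x|}$. Second, every bounded solution of $-\Delta\phi+\phi=pU^{p-1}\phi$ is a linear combination of $\partial_1U,\dots,\partial_nU$.

The interaction of two peaks is described by
\[
\Psi(|x|)=(U^p*U)(x),\qquad \psi=-\Psi',\qquad \kappa(r)=-\frac{r\psi'(r)}{\psi(r)} .
\]

\begin{lemma}\label{lem:psi}
As $r\to\infty$,
\[
\psi(r)=(c+o(1))\,r^{-\frac{n-1}2}e^{-r},\qquad \kappa(r)=r+\frac{n-1}2+o(1),\qquad \psi''=O(\psi).
\]
\end{lemma}

\begin{proof}
We have $-\Psi''-\frac{n-1}r\Psi'+\Psi=U^p*U^p>0$. The right--hand side and its derivative are $O(e^{-\gamma r})$ for some $\gamma>1$. Variation of constants gives
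\[
\Psi=c\,r^{1-n/2}K_{n/2-1}(r)+O(e^{-\gamma r}),\qquad \psi=c\,r^{1-n/2}K_{n/2}(r)+O(e^{-\gamma r}),
\]
where $K_\nu$ is the modified Bessel function. The expansion of $K_\nu$ yields the first claim and $\Psi/\psi=1-\frac{n-1}{2r}+O(r^{-2})$. The other two follow from $\psi'=-\frac{n-1}r\psi-\Psi+U^p*U^p$.
\end{proof}

\section{The Melnikov function}\label{sec:mel}

Let $\fh=\{X\in\fg: XV\equiv0\}$, and fix a linear complement $\fm$ of $\fh$ in $\fg$. For a compactly supported measure $\rho$ define $M_\rho\colon\fm\to\fm^*$ by
\[
M_\rho(Y)[X]=\int (XV)(e^Yx)\,d\rho(x).
\]
This map plays the r\^ole of the gradient of the Melnikov function. A probability measure $\rho$ is balanced if and only if $M_\rho(0)=0$. If $\rho$ has a smooth density then $M_\rho$ is smooth, and we call $\rho$ \emph{nondegenerate} when $DM_\rho(0)$ is invertible.

Nondegeneracy will come from a Liouville theorem. It belongs to the circle of results of \cite{Gu}, and we prove it by the entropy method of Avez, Derriennic, Kaimanovich and Vershik, see \cite{KV}.

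\begin{lemma}\label{lem:liou}
Let $X,Y\in\fg$. If $V$ is bounded and $X^2V+YV=0$ in the sense of distributions, then $XV=0$.
\end{lemma}

\begin{proof}
Convolution with a radial mollifier commutes with Killing fields. So we may assume that $V$ is smooth and Lipschitz.

Let $S_t$ be the flow of the Stratonovich equation $dx=\sqrt2\,X(x)\circ d\beta_t+Y(x)\,dt$, where $\beta$ is a Brownian motion. Its generator is $X^2+Y$, so $V(S_tx)$ is a bounded martingale for each $x$. The maps $S_t$ belong to $G$. At integer times $S_m=g_m\cdots g_1$, with $g_i$ independent and identically distributed. Moreover $\mathbb E|S_m0|\leq m\,\mathbb E|g_10|\leq Cm$.

Fix a large integer $k$. Let $\xi$ be independent of the $g_i$ and uniformly distributed on the ball of radius $k^{-2}$ around the identity of $G$. Let $H_m$ be the differential entropy of $\xi S_m$ with respect to the Haar measure of $G\simeq SO(n)\times\Rn$, which is bi--invariant. Then $H_0\geq-C\log k$, and the bound on the first moment gives $H_k\leq C\log k$.

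Conditionally on $g_1$, the law of $\xi S_m$ is a right translate of the law of $\xi S_{m-1}$. Hence the mutual information of $g_1$ and $\xi S_m$ equals $H_m-H_{m-1}$. For some $m\leq k$ it is at most $Ck^{-1}\log k$, and Pinsker's inequality gives
\[
\mathbb E\,\big|\,\mathbb E[V(\xi S_mx)\mid g_1]-\mathbb E\,V(\xi S_mx)\big|\leq C\sqrt{k^{-1}\log k}.
\]
Since $V$ is Lipschitz, dropping $\xi$ changes the left--hand side by at most $Ck^{-2}(k+|x|)$. By the martingale property it then becomes $\mathbb E|V(g_1x)-V(x)|$. Letting $k\to\infty$ we find $V(S_1x)=V(x)$ almost surely. It\^o's isometry gives $\mathbb E\int_0^1(XV)^2(S_tx)\,dt=0$, whence $XV(x)=0$.
\end{proof}

\begin{proposition}\label{prop:mel}
Let $(V1)$--$(V2)$ hold. Then balanced measures exist, and each of them is a $\dist_1$--limit of nondegenerate balanced measures.
\end{proposition}

\begin{proof}
For $\varphi\in C_0^\infty(\Rn)$, of any sign, put $a(\varphi)=M_\varphi(0)\in\fm^*$ and $A_\varphi=DM_\varphi(0)$. Thus $A_\varphi(Y,X)=\langle YXV,\varphi\rangle$. If $a(\varphi)=0$, this bilinear form is symmetric, because $[Y,X]\in\fg$.

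\smallskip\noindent{\sl Step 1.} Among the $\varphi$ with $a(\varphi)=0$, choose $\varphi_0$ so that $A_{\varphi_0}$ has maximal rank. We claim that $A_{\varphi_0}$ is invertible. Let $X\in\fm$ lie in its kernel. If $a(\varphi)=0$ then $A_\varphi(X,X)=0$, since otherwise $A_{\varphi_0+t\varphi}$ would have larger rank for small $t\neq0$. So the distribution $X^2V$ vanishes on the common kernel of the finite dimensional family of distributions $YV$, $Y\in\fm$. Therefore $X^2V+YV=0$ for some $Y$. By Lemma \ref{lem:liou}, $X\in\fh\cap\fm=\{0\}$.

\smallskip\noindent{\sl Step 2.} The set $\{a(\varphi):\varphi\geq0\}$ is a convex cone in $\fm^*$. By $(V2)$ it lies in no closed half--space, so it is all of $\fm^*$. Take $\varphi_1\geq0$, nonzero and equal to $1$ on the support of $\varphi_0$. Take $\varphi_2\geq0$ with $a(\varphi_2)=-a(\varphi_1)$, and set $\varphi_*=\varphi_1+\varphi_2+t\varphi_0$. Then $a(\varphi_*)=0$, and $\det A_{\varphi_*}$ is a nonzero polynomial in $t$. For small $t>0$, a multiple of $\varphi_*$ is thus a nondegenerate balanced measure.

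\smallskip\noindent{\sl Step 3.} Let $\rho$ be balanced and let $\rho_s$ be its mollification, so that $a(\rho_s)\to0$ as $s\to0$. Fix nonnegative test functions whose images under $a$ are the vectors of a basis of $\fm^*$ and their opposites. Adding to $\rho_s$ a combination of them with small nonnegative coefficients, we make $a$ vanish. We then add $t\varphi_*$. The determinant is again a nonzero polynomial in $t$, so it suffices to take $t>0$ small and to normalize.
\end{proof}

\section{Rigid nets}\label{sec:nets}

The potential plays no r\^ole in this section.

\begin{definition}
A \emph{net} is a connected finite union of closed segments in $\Rn$, called \emph{bars}, such that two bars are either disjoint or meet at a common endpoint with an angle larger than $\pi/3$. The endpoints $z^0_a$ are the \emph{nodes}. The normalized length measure of a net $\cN$ is denoted by $\rho_\cN$.
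\end{definition}

Orient the bars. If $v=(v_a)$ is a family of vectors indexed by the nodes and the bar $B$ goes from $a$ to $b$, put $v_B=v_b-v_a$. Given signs $s_B=\pm1$ and numbers $\nu_B>0$, the energy of a position $z=(z_a)$ of the nodes is
\begin{equation}\label{eq:E}
\cE(z)=-\sum_Bs_B\,\nu_B\,\Psi(d_B),\qquad d_B=|z_B|/\nu_B .
\end{equation}
Later $B$ will carry about $\nu_B/h$ peaks, consecutive ones being at distance $d_B$. Define $t_B=z_B/|z_B|$ and the \emph{force density} $\omega_B=s_B\psi(d_B)/|z_B|$. Then
\begin{equation}\label{eq:hess}
\cE'(z)v=\sum_B\omega_B\,z_B\cdot v_B,\qquad
\cE''(z)[v,v]=\sum_B\omega_B\big(|v_B|^2-(1+\kappa(d_B))(t_B\cdot v_B)^2\big).
\end{equation}
The energy is invariant under isometries. At a critical point, $\ker\cE''(z)$ therefore contains
\[
\cT(z)=\{(X(z_a))_a: X\in\fg\}.
\]
If the points $z_a$ span an affine space of dimension $j$, then $\dim\cT(z)=D_j:=\binom{n+1}2-\binom{n-j}2$.

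\begin{definition}\label{def:rigid}
A net is \emph{rigid} if for every large $d$ one can choose $s_B$, $\nu_B$ and a critical point $z=z(d)$ of $\cE$, lying in the affine span of the net, in such a way that
\begin{enumerate}
\item $z\to z^0$ and $d_B=d+O(\log d)$ as $d\to\infty$;
\item $|\cE''(z)v|\geq d^{-C}e^{-d}|v|$ for all $v\perp\cT(z)$.
\end{enumerate}
\end{definition}

Rigidity is preserved by similarities of $\Rn$. By Lemma \ref{lem:psi}, the derivatives of $\cE$ of order at most three are bounded by $d^Ce^{-d}$ within distance $1/d$ of $z$.

\begin{lemma}\label{lem:oct}
Let $u_0,\dots,u_7$ be the vertices of a regular octagon inscribed in the unit circle of $\R^2\subset\Rn$. The net formed by this octagon, the octagon with vertices $2u_j$ and the spokes $[u_j,2u_j]$ is rigid.
\end{lemma}

\begin{proof}
The smallest angle is $3\pi/8$. In this proof $s=\sin\frac\pi8$ and $c=\cos\frac\pi8$. Take $s_B=-1$ on the outer sides and $s_B=1$ elsewhere. Choose $\nu_B$ so that at $z^0$ we have $d_B=d$ on all sides and $d_B=\bar d$ on the spokes, where $\psi(\bar d)=2s\,\psi(d)$. Then $z=z^0$ is a critical point. Write $\kappa=\kappa(d)$ and $\bar\kappa=\kappa(\bar d)$. By Lemma \ref{lem:psi},
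\begin{equation}\label{eq:gap}
\lim(\bar\kappa-\kappa)=\lim(\bar d-d)=-\log(2s)>0 .
\end{equation}
Let $t_j$ be the unit vector along $u_{j+1}-u_j$, and set
\begin{align*}
Q(v)&=\frac1{4s^2}\sum_j\big(|v_{j+1}-v_j|^2-(1+\kappa)(t_j\cdot(v_{j+1}-v_j))^2\big),\\
Q_0(v)&=\sum_j\big(|v_j|^2-(1+\bar\kappa)(u_j\cdot v_j)^2\big).
\end{align*}
Write the displacements of $u_j$ and $2u_j$ as $\xi_j+\zeta_j$ and $\xi_j+2\zeta_j$. By \eqref{eq:hess} the Hessian, divided by $2s\,\psi(d)$, equals
\[
Q(\xi+\zeta)-\tfrac12Q(\xi+2\zeta)+Q_0(\zeta)=\tfrac12Q(\xi)-(Q-Q_0)(\zeta).
\]
Both forms split into Fourier modes $l=-3,\dots,4$. Put $S=\sin\frac{\pi l}8$, $K=\cos\frac{\pi l}8$ and $T=cS/s$.

For each of the $n-2$ components normal to the plane, the symbols of $Q$ and $Q-Q_0$ are $S^2/s^2$ and $S^2/s^2-1$. The first vanishes only for $l=0$ and the second only for $l=\pm1$.

In the plane take $v_j=(\alpha u_j-i\beta u_j^\perp)e^{i\pi jl/4}$. The components of $v_{j+1}-v_j$ along and across $t_j$ have moduli $2s|K\alpha+T\beta|$ and $2s|T\alpha+K\beta|$. Up to the factor $8$ we obtain
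\[
Q=|T\alpha+K\beta|^2-\kappa|K\alpha+T\beta|^2,\qquad
Q-Q_0=\begin{pmatrix}T^2+\kappa S^2+\bar\kappa-\kappa&(1-\kappa)TK\\(1-\kappa)TK&-S^2-\kappa T^2\end{pmatrix}.
\]
We have $\det Q=-\kappa(S^2/s^2-1)^2$. It vanishes only for $l=\pm1$, and then $Q=(1-\kappa)c^2|\alpha\pm\beta|^2$ has rank one. For $l\neq0$ the diagonal entries of $Q-Q_0$ have opposite signs, so its determinant is negative and bounded away from zero. For $l=0$ we have $Q-Q_0=(\bar\kappa-\kappa)|\alpha|^2$, and \eqref{eq:gap} applies.

Thus the nullity is $3(n-2)+3=D_2$. All entries are $O(d)$, so the other eigenvalues of the Hessian have modulus at least $d^{-C}e^{-d}$.
\end{proof}

A rigid net can support new parts, provided these carry much smaller forces.

\begin{lemma}\label{lem:op}
Let $\cN$ be rigid. A net obtained from $\cN$ by one of the following operations is rigid.
\begin{description}
\item[(A)] Declaring an interior point of a bar to be a node.
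\item[(B)] Adding a bar between two nodes.
\item[(C)] When $\cN$ spans $\R^j$ with $j<n$, adding a node $y\in\R^{j+1}\setminus\R^j$ and bars from $y$ to some nodes $z_b^0$, with unit directions $t_b$. Here we require numbers $\omega_b\neq0$ such that
\[
\sum_b\omega_b(y-z_b^0)=0,\qquad\Theta:=\sum_b\omega_b\,t_b\otimes t_b\ \text{ is invertible on }\R^{j+1}.
\]
\end{description}
\end{lemma}

\begin{proof}
(A) Divide $z_B$ and $\nu_B$ in the ratio $\vartheta:1-\vartheta$ in which the new node divides the bar. We get a critical point with the same $d_B$. Write the displacement of the new node as the linear interpolation of those of the endpoints plus a vector $w$. The new Hessian is the direct sum of the old one and of
\[
\frac{\omega_B}{\vartheta(1-\vartheta)}\big(|w|^2-(1+\kappa(d_B))(t_B\cdot w)^2\big).
\]

(C) The vectors $y-z_b^0$ span $\R^{j+1}$. After changing the $\omega_b$ by $o(1)$ we may therefore assume $\sum\omega_b(y-z_b)=0$, where $z=z(d)$. Put $\tau=d^{-M}e^{-d}$. Choose the parameters of the new bars so that their force densities at $(z,y)$ are $\tau\omega_b$. Their spacings are then $d+O(\log d)$. Below, $C$ does not depend on $M$, and $d$ is large depending on $M$.

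Let $\cE_1$ be the energy of the new bars. Its derivatives of order at most three are bounded by $d^C\tau$ within distance $1/d$ of $(z,y)$. At $(z,y)$ we have $\nabla_y\cE_1=0$, and $\nabla_y^2\cE_1=-\tau d\,(\Theta+o(1))$ on $\R^{j+1}$. Let $\Pi$ be the orthogonal projection onto $\cT(z)^\perp$, and consider
\[
(v,w)\longmapsto\big(e^d\,\Pi\nabla_z(\cE+\cE_1),\ \tau^{-1}\nabla_y\cE_1\big)(z+v,y+w).
\]
By reflection in $\R^{j+1}$, this map preserves the space of pairs with $v\perp\cT(z)$ and $v_a,w\in\R^{j+1}$. We restrict it to that space.

Its value at the origin is $O(d^{C-M})$. Up to an error $O(d^{C-M})$, its differential there is block triangular with inverse bounded by $d^C$. Its second derivatives are bounded by $d^C$. For $M$ large the contraction principle gives a zero with $|v|+|w|\leq d^{C-M}$.

At this point $\gamma=\nabla_z(\cE+\cE_1)$ lies in $\cT(z)$, so $\gamma_a=X(z_a)$ with $|X|\leq C|\gamma|$. Invariance of the energy gives $\sum\gamma_a\cdot X(z_a+v_a)=0$. Hence $|\gamma|^2\leq C|v||\gamma|^2$, so $\gamma=0$ and we have a critical point.

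Let $H$ be the Hessian of $\cE+\cE_1$ there. The same triangular structure gives
\[
|H(v',w')|\geq d^{-C}\tau\,|(v',w')|\qquad\text{for all }v'\perp\cT(z),\ w'\in\R^{j+1}.
\]
These vectors form a subspace of codimension $D_j+n-j-1=D_{j+1}$. So $H$ has at most $D_{j+1}$ eigenvalues of modulus less than $d^{-C}\tau$, and the rigid motions account for all of them.

(B) Repeat the proof of (C) in the span of $\cN$, without the variable $y$, giving the new bar the force density $\tau$.
\end{proof}

\begin{proposition}\label{prop:net}
Let $\rho$ be a compactly supported probability measure. There are rigid nets $\cN$, spanning $\Rn$ and contained in a fixed ball, with $\dist_1(\rho_\cN,\rho)$ arbitrarily small.
\end{proposition}

\begin{proof}
Let a net span $\R^j=\R^{j-1}\times\R$, and call the last direction vertical. A \emph{shaft} is a pair $(P,I)$ with the following properties: $P\subset\R^{j-1}$ is finite, its convex hull $\widehat P$ has nonempty interior, $I$ is an open interval, and the net meets $\widehat P\times I$ exactly in $P\times I$. Two opposite sides of the inner octagon form a shaft of the net of Lemma \ref{lem:oct}.

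\smallskip\noindent{\sl Step 1: new vertical bars.} Let $I'\Subset I$, and let $x'\notin P$ lie on a segment joining two points of $P$. We may assume that this segment contains no other point of $P$. Using (A) and (B), join the two vertical bars by a horizontal bar below $I'$ and by another one above $I'$. Then join these two rungs by a vertical bar over $x'$. All new angles are $\pi/2$ or $\pi$, and $(P\cup\{x'\},I')$ is a shaft.

Every point of a convex polytope lies on a segment from a vertex to a proper face. By induction we can thus add vertical bars over any finite set of interior points of $\widehat P$. All auxiliary vertical bars stand over $\partial\widehat P$, and $I$ shrinks as little as we wish.

\smallskip\noindent{\sl Step 2: one more dimension.} Let a rigid net span $\R^j$, $2\leq j<n$, and have a shaft. After a similarity, the ball $B(0,3)$ of $\R^j$ lies in $\widehat P\times I$ and misses the net. Put $a_1=2$ and $a_i=1$ for $2\leq i\leq j$.

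By Step 1 add vertical bars through the points $\pm a_ie_i$ and $\pm\frac12a_ie_i$, $i<j$. Join the two bars through $\pm e_1$ by four rungs passing through $\pm e_j$ and $\pm\frac12e_j$. Now for every $i\leq j$ the points $\pm a_ie_i$ and $\pm\frac12a_ie_i$ lie on bars perpendicular to $e_i$. Declare them to be nodes.

Join $y=\frac12e_{j+1}$ to the $2j$ points $\pm a_ie_i$. These legs are perpendicular to the bars they meet, and their angles at $y$ exceed $\pi/3$. Give the two legs of index $i$ the weight $\omega_i$, where $\omega_1=1-j$ and $\omega_i=1$ otherwise. The first condition in (C) holds because $\sum\omega_i=0$. With $\ell_i^2=a_i^2+\frac14$, the matrix $\Theta$ is diagonal, with entries
\[
\frac{2\omega_ia_i^2}{\ell_i^2}\neq0\quad(i\leq j),\qquad\frac12\sum_i\frac{\omega_i}{\ell_i^2}=\frac{j-1}2\Big(\frac45-\frac4{17}\Big)\neq0 .
\]
So the new net is rigid.

Finally join each point $\pm\frac12a_ie_i$ to the midpoint of the leg above it. These bars are parallel to $e_{j+1}$. They meet the legs at angles whose cosine is at most $1/\sqrt5<1/2$. They form a shaft in $\R^{j+1}$, with $I=(0,\frac14)$.

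\smallskip\noindent{\sl Step 3: loading the net.} By Lemma \ref{lem:oct} and Step 2 there is a rigid net spanning $\Rn$ with a shaft. After a similarity, the support of $\rho$ lies in the interior of $\widehat P\times I$. Approximate $\rho$ by a finite sum $\sum m_\alpha\delta_{(x'_\alpha,t_\alpha)}$, with rational weights and distinct points $x'_\alpha\notin P$.

For small $r>0$, add vertical bars over $x'_\alpha\pm re_1$. Join the $\alpha$--th pair by $Nm_\alpha$ rungs at heights within $r$ of $t_\alpha$, where $N$ is a large multiple of the denominators. As $N\to\infty$ the length of the rest of the net becomes negligible. Thus $\rho_\cN$ is eventually within $3r$ of the finite sum.
\end{proof}

\section{A Liapunov--Schmidt type reduction}\label{sec:LS}

Let $\Sigma=\{x_1,\dots,x_k\}\subset\Rn$ have mutual distances at least $\ell$, and let $\sigma_i=\pm1$. Fix a nonzero radial function $0\leq\chi\in C_0^\infty(B(0,1))$, and put
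\[
U_i=\sigma_iU(\cdot-x_i),\qquad w=\sum_iU_i,\qquad Z_i=(\chi\nabla U)(\cdot-x_i).
\]
All estimates have to be independent of $k$. They rest on the packing bound
\[
\sum_{j\neq i}e^{-\gamma|x_i-x_j|}\leq C_\gamma e^{-\gamma\ell}\qquad(\gamma>0,\ \ell\geq1).
\]
The next lemma is of a known type, compare \cite{AW,dPWY}.

\begin{lemma}\label{lem:LS}
Fix $\theta\in(0,1)$. If $\ell$ is large and $\mu\leq e^{-\ell}$, there are $u=w+\phi$ and $c_i\in\Rn$, depending continuously on the points, such that
\begin{equation}\label{eq:proj}
-\Delta u+u+\mu V(hx)u-f(u)=\sum_ic_i\cdot Z_i
\end{equation}
and
\begin{equation}\label{eq:est}
|\phi|+|\nabla\phi|\leq Ce^{-q\ell/2},\qquad|u|+|\nabla u|\leq Ce^{-\theta\dist(x,\Sigma)} .
\end{equation}
The constants and the lower bound on $\ell$ do not depend on $k$, $h$ or the points.
\end{lemma}

\begin{proof}
{\sl Step 1.} Consider bounded solutions of the linear problem
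\[
-\Delta\phi+\phi-\sum_if'(U_i)\phi=g+\sum_ic_i\cdot Z_i,\qquad\int\phi Z_i=0 .
\]
We claim that $\|\phi\|_\infty+\max|c_i|\leq C\|g\|_\infty$. Testing with $\nabla U_i$ gives $\max|c_i|\leq C\|g\|_\infty+o(1)\|\phi\|_\infty$ as $\ell\to\infty$. If the claim fails, there is a sequence with $\ell\to\infty$, $\|\phi\|_\infty=1$ and $\|g\|_\infty+\max|c_i|\to0$.

Fix $R$ such that $\sum f'(U_i)\leq\frac12$ outside the balls $B(x_i,R)$. By the maximum principle, $|\phi|\geq\frac12$ somewhere in one of these balls. Translating its centre to the origin, we find in the limit a nonzero bounded solution of $-\Delta\phi+\phi=pU^{p-1}\phi$ with $\int\phi\chi\nabla U=0$. This is impossible, and the claim follows.

After applying $(1-\Delta)^{-1}$, the problem is a compact perturbation of the identity of $C_b(\Rn)\times\R^{nk}$. Hence it is uniquely solvable for every $g\in L^\infty$.

\smallskip\noindent{\sl Step 2.} Equation \eqref{eq:proj} is the linear problem with $g=E+N(\phi)$, where
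\begin{align*}
E&=f(w)-\sum_if(U_i)-\mu V(hx)w,\\
N(\phi)&=f(w+\phi)-f(w)-\sum_if'(U_i)\phi-\mu V(hx)\phi .
\end{align*}
At a point whose nearest peak is $x_i$ we have, for $j\neq i$,
\[
|U_j|\leq Ce^{-|x_i-x_j|/2},\qquad|U_i|^{p-1}|U_j|\leq C|U_iU_j|^{q/2}\leq Ce^{-q|x_i-x_j|/2}.
\]
Hence $\|E\|_\infty\leq Ce^{-q\ell/2}$. On a ball of $L^\infty$ of radius $Ce^{-q\ell/2}$ the Lipschitz constant of $N$ is $o(1)$. The contraction principle and the interior gradient estimate give $\phi$, its continuous dependence and the first bound.

\smallskip\noindent{\sl Step 3.} Let $\theta<\theta_1<1$. For a fixed large $R$ and for $\ell$ large, we have $|u|^{p-1}+\mu|V|\leq1-\theta_1^2$ outside the balls $B(x_i,R)$. The maximum principle gives
\[
|u|\leq C\sum_ie^{-\theta_1|x-x_i|}\leq Ce^{-\theta\dist(x,\Sigma)} .
\]
The same bound for $\nabla u$ follows from the equation.
\end{proof}

We measure the multipliers by the vectors
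\begin{equation}\label{eq:b}
b_i=\int(c_i\cdot Z_i)\nabla u=\sigma_i\big(\beta\Id+o(1)\big)c_i,\qquad\beta=\int\chi(\partial_1U)^2>0 .
\end{equation}
One should think of $b_i$ as the force on the $i$--th peak. An error of fixed size at each peak would be fatal, since $k$ will be of order $1/h$. The next lemma shows that the errors cancel in pairs.

Suppose that the points are the vertices of a connected graph of degree at most $C_0$, with graph distance $m_{ij}$. Suppose also that, for fixed $C_0,\eta_0>0$ and large $d$,
\begin{description}
\item[$(G1)$] $\big||x_i-x_j|-d\big|\leq C_0\log d$ if $m_{ij}=1$;
\item[$(G2)$] $|x_i-x_j|\geq(1+\eta_0m_{ij})\,d$ if $m_{ij}\geq2$;
\item[$(G3)$] $h|x_i|\leq C_0$, $hk\leq C_0$ and $h,\mu\leq e^{-2d}$.
\end{description}
Put
\[
\mathbf F(\xi)=\psi(|\xi|)\frac{\xi}{|\xi|},\qquad b_i^0=\sum_{j:\,m_{ij}=1}\sigma_i\sigma_j\mathbf F(x_j-x_i).
\]
We also write $V=V_1+V_2$, where $V_1\in C_0^1(\Rn)$ and $V_2=0$ on $B(0,C_0+1)$.

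\begin{lemma}\label{lem:force}
There is $\eta\in(0,1)$ with the following property. If a set $J$ of vertices is joined to its complement by $e(J)\geq1$ edges, then
\[
\Big|\sum_{i\in J}(b_i-b_i^0)\Big|\leq C\,e(J)\,e^{-(1+\eta)d}.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:LS} with $\ell=d-C_0\log d$ and with $\theta$ so close to $1$ that $\theta^2\min\{1+\eta_0,1.06\}>1$. The number $\eta>0$ may decrease from line to line.

\smallskip\noindent{\sl Step 1.} Introduce the stress tensor
\[
S=\nabla u\otimes\nabla u-\Big(\frac12|\nabla u|^2+\frac12\big(1+\mu V_1(hx)\big)u^2-F(u)\Big)\Id .
\]
By \eqref{eq:proj},
\[
\dive S=-\sum_i(c_i\cdot Z_i)\nabla u+\mathbf r,\qquad\mathbf r=\mu V_2(hx)u\nabla u-\frac{\mu h}2u^2(\nabla V_1)(hx).
\]
By \eqref{eq:est} and $(G3)$, $\int|\mathbf r|\leq C\mu k(h+e^{-c/h})\leq Ce^{-2d}$.

Let $\Omega_i$ be the Voronoi cell of $x_i$ and $\mathbf n$ its outer normal. Put $P_{ij}=-\int_{\partial\Omega_i\cap\partial\Omega_j}S\mathbf n$, so that $P_{ij}=-P_{ji}$. Integrating over the cells with $i\in J$ we obtain
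\begin{equation}\label{eq:cut}
\sum_{i\in J}b_i=\sum_{i\in J,\ j\notin J}P_{ij}+O(e^{-2d}).
\end{equation}

\smallskip\noindent{\sl Step 2.} On the common face of $\Omega_i$ and $\Omega_j$ we have $\dist(x,\Sigma)=|x-x_i|\geq\frac12|x_i-x_j|$. So \eqref{eq:est} gives $|P_{ij}|\leq Ce^{-\theta^2|x_i-x_j|}$. Every path from $J$ to its complement uses one of the $e(J)$ edges. Hence at most $e(J)C^m$ pairs in \eqref{eq:cut} have $m_{ij}=m$. By $(G2)$ the pairs with $m_{ij}\geq2$ contribute at most
\[
e(J)\sum_{m\geq2}C^me^{-\theta^2(1+\eta_0m)d}\leq C\,e(J)\,e^{-(1+\eta)d}.
\]

\smallskip\noindent{\sl Step 3.} Let $m_{ij}=1$. Let $H$ be the half--space of points closer to $x_i$ than to $x_j$. Let $D\subset\partial H$ be the disc of radius $d/5$ around the midpoint of $x_i$ and $x_j$.

By the parallelogram law, every other peak is at distance at least $(\frac{\sqrt3}2-o(1))d$ from the midpoint, hence at least $0.66\,d$ from $D$. The points of $D$ are within $0.54\,d$ of $x_i$. So $D$ is contained in the common face. Since $q>1$, on $D$ we have
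\[
S=S_0+O(e^{-(1+\eta)d}),\qquad S_0=\nabla v\otimes\nabla v-\tfrac12(|\nabla v|^2+v^2)\Id,\quad v=U_i+U_j .
\]
On $\partial H\setminus D$ we have $|x-x_i|\geq0.53\,d$. So the rest of the face contributes $O(e^{-(1+\eta)d})$ to the flux of $S$, and $\partial H\setminus D$ contributes $O(e^{-(1+\eta)d})$ to the flux of $S_0$. Since $\dive S_0=(\Delta v-v)\nabla v$,
\[
P_{ij}=\int_H\big(f(U_i)+f(U_j)\big)\nabla(U_i+U_j)+O(e^{-(1+\eta)d}).
\]
The two diagonal terms are integrals of $F(U_i)$ and $F(U_j)$ over $\partial H$. They are $O(d^Ce^{-(p+1)d/2})$, and so are $\int_Hf(U_j)\nabla U_i$ and $\int_{\Rn\setminus H}f(U_i)\nabla U_j$. What remains is
\[
\int_\Rn f(U_i)\nabla U_j=-\sigma_i\sigma_j\nabla_{x_j}\Psi(|x_j-x_i|)=\sigma_i\sigma_j\mathbf F(x_j-x_i).
\]
As $\mathbf F$ is odd, the sum of these terms over the edges leaving $J$ is $\sum_{i\in J}b_i^0$.
\end{proof}

\section{The finite dimensional problem}\label{sec:fin}

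\begin{proposition}\label{prop:sol}
Let $\rho$ be a nondegenerate balanced measure and let $\delta>0$. There are $d_0,L>0$ such that, for $d\geq d_0$ and $0<h,\mu\leq e^{-2d}$, equation \eqref{P} has a sign--changing solution $u\in H^1$ with
\[
\dist_1(\rho_u,\rho)<\delta,\qquad\Big|hd\int u^2-L\Big|<\frac L4 .
\]
\end{proposition}

\begin{proof}
Choose a ball $\mathcal D\subset\fm$ centred at $0$, so small that $0$ is the only zero of $M_\rho$ in $\overline{\mathcal D}$ and that $\dist_1(e^Y_*\rho,\rho)<\delta/3$ for $Y\in\overline{\mathcal D}$. By Proposition \ref{prop:net} fix a rigid net $\cN$ spanning $\Rn$ such that $\dist_1(\rho_\cN,\rho)<\delta/3$ and
\begin{equation}\label{eq:rouche}
|M_{\rho_\cN}-M_\rho|<\tfrac12|M_\rho|\quad\text{on }\partial\mathcal D .
\end{equation}
From now on constants may depend on $\cN$, and $o(1)$ refers to $d\to\infty$, uniformly in $h$ and $\mu$.

\smallskip\noindent{\sl Step 1: the configurations.} Let $z$, $s_B$, $\nu_B$ be as in Definition \ref{def:rigid}. Choose even integers $N_B$ with $|hN_B-\nu_B|\leq h$. Let $\cE_h$ be the energy \eqref{eq:E} with $hN_B$ in place of $\nu_B$.

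Let $r\leq1/d$; it will be fixed in a moment. Let $\mathcal U$ be the set of triples $(Y,v,y)$ such that $Y\in\mathcal D$, $v\perp\cT(z)$, $|v|<r$, and $y=(y_{B,l})_{1\leq l\leq N_B}$ is a family of vectors with
\[
|y_{B,l}|<r,\qquad\sum_ly_{B,l}=0 .
\]
To a point of $\overline{\mathcal U}$ we attach a configuration as follows. Put a peak at each point $(z_a+v_a)/h$. Join the two peaks at the ends of $B$ by a chain of peaks whose successive steps are
\[
\xi_{B,l}=\xi_B+y_{B,l},\qquad\xi_B=\frac{z_B+v_B}{hN_B}.
\]
Then move everything by the isometry $x\mapsto h^{-1}e^Y(hx)$. The peaks at the nodes are positive. Along $B$ the signs are constant if $s_B=1$ and alternate if $s_B=-1$, which is possible because $N_B$ is even. Both kinds of bar occur, since $0=\cE'(z)z=\sum\omega_B|z_B|^2$. Consecutive peaks are the edges of our graph.

Conditions $(G1)$ and $(G3)$ are clear, with $k\leq C/(hd)$. To check $(G2)$, note that $\xi_{B,l}=d\,(t_B^0+o(1))$, where $t_B^0$ is the direction of the bar $B$ of $\cN$. Let $\alpha>\pi/3$ be the smallest angle of $\cN$. Two peaks which are $m\geq2$ steps apart along one bar, or along two adjacent bars, have distance at least $(\sin\frac\alpha2-o(1))\,md$, and $\sin\frac\alpha2>\frac12$. Two peaks on disjoint bars have distance at least $c/h\geq c\,kd$. Thus $(G2)$ holds.

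The constants $C_0$ and $\eta_0$ do not depend on $r$. With $\eta$ from Lemma \ref{lem:force}, we now fix $r=e^{-\eta d/2}$.

\smallskip\noindent{\sl Step 2: the reduced equations.} Let $u$ be given by Lemma \ref{lem:LS}. By \eqref{eq:est}, $\int_{\Omega_i}u^2=\int U^2+o(1)$ and $\int_{\Omega_i}|x-x_i|u^2\leq C$. It follows that, uniformly on $\overline{\mathcal U}$,
\begin{equation}\label{eq:mass}
\dist_1(\rho_u,e^Y_*\rho_\cN)=o(1),\qquad hd\int u^2=L+o(1),\quad L:=\operatorname{length}(\cN)\int U^2 .
\end{equation}
For $X\in\fg$ put $X^h(x)=X(hx)$, which is again a Killing field, and
\[
M[X]=-\frac1{h\int u^2}\int V(hx)\,X^h(u^2)\,dx .
\]
Integration by parts shows that $M[X]=0$ for $X\in\fh$, and that
\[
M[X]=\int XV_1\,d\rho_u+O(e^{-c/h})|X|
\]
in general. Regarding $M$ as an element of $\fm^*$, we deduce from \eqref{eq:mass} that
\begin{equation}\label{eq:M}
M=M_{\rho_\cN}(Y)+o(1).
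\end{equation}
Below, $a$ runs over the peaks at the nodes and $i$ over the other peaks. For $t\in[0,1]$ put $b^t=tb+(1-t)b^0$. With $\Pi$ the orthogonal projection onto $\cT(z)^\perp$, define
\[
\Phi_t(Y,v,y)=\Big((R_Y^{-1}b_i^t)_i,\ \ \Pi(R_Y^{-1}b_a^t)_a,\ \ tM+(1-t)M_\rho(Y)\Big).
\]
This is a continuous map of $\overline{\mathcal U}$ into a space of the same dimension.

\smallskip\noindent{\sl Step 3: there are no zeros on $\partial\mathcal U$.} Let $\Phi_t(Y,v,y)=0$. By \eqref{eq:rouche} and \eqref{eq:M}, $Y\notin\partial\mathcal D$.

Let $J$ be the set of peaks of a bar $B$ lying between its $l$--th and its $l'$--th step. Then $e(J)=2$ and $\sum_Jb_i^t=0$. The sum $\sum_Jb_i^0$ telescopes, so Lemma \ref{lem:force} gives
\[
|\mathbf F(\xi_{B,l})-\mathbf F(\xi_{B,l'})|\leq Ce^{-(1+\eta)d}.
\]
By Lemma \ref{lem:psi}, the inverse of $D\mathbf F(\xi_B)$ is bounded by $d^Ce^d$, and $|D^2\mathbf F|\leq d^Ce^{-d}$ on $B(\xi_B,r)$. Hence $|y_{B,l}-y_{B,l'}|\leq d^Ce^{-\eta d}$. Since the $y_{B,l}$ have sum zero,
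\[
|y_{B,l}|\leq d^Ce^{-\eta d}<r .
\]
We use this bound, Lemma \ref{lem:force} with $J=\{a\}$, and $h\leq e^{-2d}$. They yield
\[
(R_Y^{-1}b_a^t)_a=-\nabla\cE_h(z+v)+O(d^Ce^{-(1+\eta)d})=-\cE''(z)v+O(d^Ce^{-(1+\eta)d}).
\]
The rigidity of $\cN$ now gives $|v|\leq d^Ce^{-\eta d}<r$.

\smallskip\noindent{\sl Step 4: the degree.} The first two components of $\Phi_0$ do not depend on $Y$. The first one vanishes if and only if $y=0$, and its derivative in $y$ is invertible there.

For $y=0$ the second component is $-\Pi\nabla\cE_h(z+v)$. Its value at $v=0$ is $O(d^Ce^{-d}h)$, and its derivative differs from $-\cE''(z)$ by $O(d^Ce^{-d}r)$. So it has exactly one zero with $|v|<r$, and this zero is nondegenerate.

The third component is $M_\rho(Y)$, whose only zero $Y=0$ is nondegenerate. Hence $\deg(\Phi_0,\mathcal U,0)=\pm1$. By Step 3, $\Phi_1$ has a zero in $\mathcal U$.

\smallskip\noindent{\sl Step 5: a zero of $\Phi_1$ gives a solution.} At such a zero $c_i=0$ away from the nodes, by \eqref{eq:b}. Moreover $(R_Y^{-1}b_a)_a\in\cT(z)$. Thus there is $X\in\fg$ with $b_a=X(e^Yz_a)$ and $|X|\leq C|b|$, where $|b|^2=\sum|b_a|^2$.

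Multiply \eqref{eq:proj} by $X^hu$ and integrate. The autonomous terms give zero because $X^h$ is a Killing field. The term with $V$ gives zero because $M$ vanishes on both $\fm$ and $\fh$. On the support of $Z_a$ we have $X^h=b_a+O((r+h)|b|)$. Therefore
\[
0=\sum_a\int(c_a\cdot Z_a)\,X^h\cdot\nabla u=|b|^2+O\big((r+h)|b|^2\big).
\]
So all the multipliers vanish, and $u$ solves \eqref{P}. By \eqref{eq:est} it belongs to $H^1$ and changes sign. The two required estimates follow from \eqref{eq:mass}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th:meas}]
By Proposition \ref{prop:mel} balanced measures exist, and we may assume that $\rho$ is nondegenerate. If $\lambda\geq\lambda_0(1+\e^2)$, then $\mu\leq\lambda_0^{-1}$ and $h\leq\lambda_0^{-1/2}$. For $\lambda_0$ large we can therefore apply Proposition \ref{prop:sol} with each of the values $d=2^jd_0$, $1\leq j\leq m$. For the resulting solutions, the numbers $h\int u^2$ lie in the disjoint intervals $(\frac{3L}{4d},\frac{5L}{4d})$. Scaling back to \eqref{NLS} proves the first part.

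Now let $\nabla V$ be bounded. Then $XV$ is continuous and grows at most linearly, so $\rho\mapsto\int XV\,d\rho$ is continuous for $\dist_1$. By Lemma \ref{lem:noether} it vanishes on every $\rho_u$ with finite first moment. This proves the converse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Theorem \ref{th:meas} shows that (c) implies (b), and (b) obviously implies (a). Suppose that (c) fails, so that $XV\geq0$ and $XV\not\equiv0$ for some $X\in\fg$. By Lemma \ref{lem:noether} any solution vanishes on the nonempty open set $\{XV>0\}$. Since it solves a linear Schr\"odinger equation with bounded potential, it vanishes identically by unique continuation. So (a) fails.
\end{proof}

We end with some concrete cases.

\begin{example}
Let $V=\arctan H$ with $H=e^{x_1}\cos x_2$. This potential has no critical point. If $XV\geq0$, then $XH$ is a nonnegative harmonic function on $\Rn$, hence a constant. It tends to $0$ as $x_1\to-\infty$, so $XV\equiv0$. Thus $(V2)$ holds, and for $\lambda\geq2\lambda_0$ there are solutions for all $\e\in(0,1]$.
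\end{example}

\begin{example}
Let $V\in C^1$ be almost periodic in the sense of Bohr, and let $(Ax+b)\cdot\nabla V\geq0$. After a radial mollification we may assume that $\nabla V$ is almost periodic too. Given $\xi\in\Rn$, there are almost periods $z_j=t_j\xi+o(t_j)$, with $t_j\to\infty$, such that $\nabla V(\cdot+z_j)\to\nabla V$. Evaluating the inequality at $x+z_j$ and dividing by $t_j$, we get $A\xi\cdot\nabla V(x)\geq0$ for all $\xi$. Hence $A\nabla V=0$. Then $b\cdot\nabla V$ is a nonnegative almost periodic function with mean zero, so it vanishes. Thus $(V2)$ holds.
\end{example}

\begin{example}
In the plane the orbits of a rotation are closed. So $(V2)$ only says that no directional derivative of $V$ is nonnegative and nonzero. In higher dimension screw motions have to be considered. On $\R^3$ the potential
\[
V=\arctan(x_3+x_1\cos x_3+x_2\sin x_3)
\]
is monotone in no direction, but it increases strictly along $\partial_3+x_1\partial_2-x_2\partial_1$. For it, \eqref{NLS} has no nontrivial solution for any $\e$ and $\lambda$.
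\end{example}

\begin{remark}
Our solutions change sign and have a large number of peaks, and we do not know whether $(V2)$ gives a solution for every $\lambda>-\inf V$. In particular, Theorem \ref{th:main} does not settle the question, recalled in \cite{dPWY}, whether a \emph{positive} solution exists for every positive potential $\lambda+V$ with a positive limit at infinity.
\end{remark}

\end{document}
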